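\documentclass{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\tp}{^{\intercal}}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]

\title{\large STORAGE CODES OF NEARLY OPTIMAL REDUNDANCY\\ ON GRAPHS WITHOUT SHORT ODD CYCLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In a storage code on a graph, the symbol at each vertex can be recovered from the symbols at its neighbors. We construct binary linear storage codes of rate $1-N^{-1/2+o(1)}$ on triangle-free graphs with $N$ vertices. The exponent $1/2$ is best possible, and the previous record was $1/4$. More generally, for each fixed $k$ we attain the optimal exponent, with rate $1-N^{-1/(k+1)+o(1)}$, on graphs with no odd cycle of length at most $2k+1$. As consequences we obtain explicit graphs showing $r(K_3,K_t)\geq t^{2-o(1)}$, and we prove that $r(C_{2k+1},K_t)=t^{1+1/k+o(1)}$.
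\end{abstract}

\noindent\textbf{\textit{Keywords.}} Storage code, Cayley graph, Minrank, Behrend construction, Ramsey number

\section{Introduction}

Let $\Gamma$ be a simple graph on $N$ vertices, each of which holds one symbol from an alphabet of size $q$. A nonempty set $\scrC$ of such assignments is a \textit{storage code} on $\Gamma$ if, within $\scrC$, the symbol at any vertex is a function of the symbols at its neighbors \cite{Maz,SD}. The \textit{rate} of $\scrC$ is $R(\scrC)=(\log_q|\scrC|)/N$, and its \textit{redundancy} is $N(1-R(\scrC))$.

Every graph carries a natural binary linear storage code. Write $A(\Gamma)$ for the adjacency matrix, and take the null space of $A(\Gamma)+I$ over $\F_2$. In this \textit{full-parity code} each bit is the sum of the neighboring bits, and the redundancy is the binary rank of $A(\Gamma)+I$.

A complete graph needs only one redundant symbol, whereas a bipartite graph needs at least $N/2$. Barg and Z\'emor \cite{BZ} asked whether the rate can approach one when triangles are forbidden. The answer is now known to be yes, so the question becomes how small the redundancy can be. We summarize what is known.

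\vspace{0.1in}
\noindent\textbf{Earlier Constructions}
\begin{itemize}
\item \textit{The generalized Hamming family:} Huang and Xiang \cite{HX}, and independently Barg, Schwartz and Yohananov \cite{BSY}, obtained full-parity codes of rate approaching one on triangle-free Cayley graphs of $\F_2^n$. In \cite{HX} the redundancy is at least of order $N/\log N$.

\item \textit{The BCH family:} Deng, Huang, Weng and Xiang \cite{DHWX} proved that the coset graphs of double-error-correcting BCH codes also give rate one in the limit. Zabokritskiy \cite{Zab} showed that the redundancy is $\Theta(N^{\theta})$ with $\theta=\log_4(1+\sqrt5)\approx0.847$.

\item \textit{The Kneser family:} Golovnev and Haviv \cite{GH} bounded the minrank of generalized Kneser graphs. This gives linear storage codes of redundancy $N^{1-\delta}$, with $\delta$ of order $k^{-2}$, on graphs with no odd cycle of length at most $2k+1$.

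\item \textit{The incidence family:} Building on the matrices of Codenotti, Pudl\'ak and Resta \cite{CPR}, Lu, Wu and Zhou \cite{LWZ} constructed triangle-free graphs with $\rank(A(\Gamma)+I)\leq 3N^{3/4}$ over every field. To our knowledge, $3/4$ is the smallest exponent obtained so far for any storage code on triangle-free graphs.
\end{itemize}

In the other direction, the redundancy is at least the independence number $\alpha(\Gamma)$. The argument of Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS} then gives the following limitation, whose short proof we recall in Section \ref{SecProofs}.

\begin{theorem}\label{Lower}
Let $k\geq1$, and let $\Gamma$ be a graph on $N$ vertices with no odd cycle of length at most $2k+1$. Then every storage code on $\Gamma$, over any alphabet, has redundancy at least $\alpha(\Gamma)\geq\frac13N^{k/(k+1)}$.
\end{theorem}

We show that the exponent in Theorem \ref{Lower} is attained for every $k$. Our main result, Theorem \ref{Main}, provides connected graphs with no odd cycle of length at most $2k+1$ and
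\[
\rank(A(\Gamma)+I)\leq N^{\frac{k}{k+1}+o(1)}
\]
over every field. We reach it in three steps. Theorem \ref{Coset} stays among the triangle-free Cayley graphs of $\F_2^n$ and gives redundancy at most $3N^{2/3}$. Theorem \ref{Paraboloid} gives triangle-free graphs with redundancy at most $\sqrt N\exp(O(\sqrt{\log N\log\log N}))$. Theorem \ref{Main} then treats all $k$.

We determine the exponent but not the exact order of growth. For triangle-free graphs the best known lower bound is $\Omega(\sqrt{N\log N})$ \cite{AKS}, and we do not know whether redundancy $\sqrt N(\log N)^{O(1)}$ is possible.

\section{Families of storage codes attaining the optimal exponent}\label{SecConstruction}

\begin{definition}
Let $X$ be a finite subset of an abelian group $G$. For $T\subseteq G$, let $[T]$ be the $X\times X$ matrix whose $(p,p')$ entry is $1$ if $p-p'\in T$ and $0$ otherwise. If $S=-S$ and $0\notin S$, then $\Gamma(X,S)$ denotes the graph on $X$ with adjacency matrix $[S]$.
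\end{definition}

Thus $\Gamma(X,S)$ is the subgraph induced on $X$ by the Cayley graph of $G$ with connection set $S$. We write $[n]=\{1,\ldots,n\}$ for a positive integer $n$, and $|\cdot|$ for the Euclidean norm of a vector. For an integer $c$, let $\gamma(c)$ be the row vector $(1,c,\ldots,c^k)$. The constructions rest on three properties.

\begin{enumerate}
\item\label{PCoset} If $T$ is a coset of a subgroup $K\leq G$, then over every field $\rank\,[T]$ is at most the number of cosets of $K$ that meet $X$.

\item\label{PConnect} Let $\Gamma$ have at least $N$ vertices and no odd cycle of length at most $2k+1$. Then there is a connected graph $\Gamma'$ with exactly $N$ vertices and no such cycle, for which $\rank(A(\Gamma')+I)\leq3\rank(A(\Gamma)+I)$ over every field.

\item\label{PGram} Let $\ell\leq2k+1$, and let $p_0,p_1,\ldots,p_\ell=p_0$ be real $D\times(k+1)$ matrices that all have the same Gram matrix $p_e\tp p_e$. Suppose that $p_e-p_{e-1}=\delta_e\gamma(c_e)$ for $e\in[\ell]$, with column vectors $\delta_e\in\R^D$ and integers $c_e$. Then $\sum_{e:\,c_e=c}\delta_e=0$ for every $c$.
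\end{enumerate}

They are proved in Section \ref{SecProofs}, as Lemma \ref{LemCoset}, Lemma \ref{LemConnect} and Proposition \ref{PropGram}. The first property alone already improves the exponent $3/4$.

\begin{theorem}[The coset family]\label{Coset}
For every $r\geq2$ there is a connected triangle-free Cayley graph of $\F_2^{3r}$, on $N=8^r$ vertices, whose full-parity code has redundancy at most $3N^{2/3}$.
\end{theorem}

\begin{proof}
Let $q=2^r$ and $X=G=\F_2^r\times\F_q^2$. For $0\leq i\leq r$, let $W_i\subseteq\F_2^r$ consist of the vectors whose first $i$ coordinates vanish. For $i\in[r]$ put $C_i=W_{i-1}\setminus W_i$, which is a coset of $W_i$. Choose distinct one-dimensional $\F_q$-subspaces $V_1,\ldots,V_r$ of $\F_q^2$, and let
\[
S=\bigcup_{i=1}^r C_i\times(V_i\setminus\{0\}).
\]

Suppose that three elements of $S$, with indices $i\leq j\leq l$, sum to zero. Their $i$th coordinates in $\F_2^r$ show that exactly two of the indices equal $i$, so $i=j<l$. The second component of the third element then lies in $V_i\cap V_l=\{0\}$, which is impossible. Hence $\Gamma(G,S)$ is triangle-free.

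Each $V_i$ contains three nonzero vectors with sum zero, so the span of $S$ contains $C_i\times\{0\}$ for every $i$. It therefore contains $W_0\times\{0\}$ and $\{0\}\times(V_1+V_2)$, and the graph is connected.

The sets $C_i$ partition $W_0\setminus\{0\}$, so over $\F_2$ we have
\[
[S]+I=[W_0\times\{0\}]+\sum_{i=1}^r[C_i\times V_i].
\]
By Property \ref{PCoset}, the rank is at most $N/2^r+\sum_{i=1}^rN/2^{2r-i}<3\cdot4^r$.
\end{proof}

\noindent\textbf{Remark.}
Starting from a subspace and cancelling its unwanted vectors by larger cosets is the method of \cite{HX,BSY}. The construction in \cite{HX} spends one coset on each cancelled vector. The gain here comes from cancelling $W_0\setminus\{0\}$ in only $r$ pieces, according to the first nonzero bit.

To reach the exponent $1/2$, the second factor of the vertex set must be about as small as the first. Dimension counting no longer excludes triangles with three different indices, so we exclude them by convexity, as in Behrend's construction \cite{Beh}.

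\begin{theorem}[The paraboloid family]\label{Paraboloid}
There is a constant $C$ such that, for all large $N$, some connected triangle-free graph on $N$ vertices has a full-parity code of redundancy at most
\[
\sqrt N\exp\left(C\sqrt{\log N\log\log N}\right).
\]
\end{theorem}

\begin{proof}
Let $D,u$ be positive integers, $B=2^u$ and $m=Du$. The vertices are the pairs $p=(x,z)$ with
\[
x\in\{0,\ldots,B-1\}^D,\qquad z\in Z:=\{0,\ldots,mB-1\}^D\times\{0,\ldots,mDB^2-1\}.
\]
Write each of $x_1,\ldots,x_D$ with $u$ binary digits and concatenate them, so that $x$ becomes a string of $m$ bits. Bit $j$ belongs to the coordinate with index $b(j)=\lceil j/u\rceil$. For $j\in[m]$ put
\[
\pi_jx=(x_1,\ldots,x_{b(j)-1},0,\ldots,0),\qquad
\lambda_j(p)=z+j\cdot\left(\pi_jx,\ |\pi_jx|^2\right)\in\Z^{D+1}.
\]
Call $p=(x,z)$ and $p'=(x',z')$ \textit{$j$-linked} if $\lambda_j(p)=\lambda_j(p')$ and the first bit at which $x_{b(j)}$ and $x'_{b(j)}$ differ exists and is bit $j$ of the string. In $\Gamma$, two vertices are adjacent if $z\neq z'$ and they are $j$-linked for some $j$.

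We first note that
\begin{equation}\label{TwoLabels}
\text{if } i<j,\ \lambda_i(p)=\lambda_i(p') \text{ and } \lambda_j(p)=\lambda_j(p'), \text{ then } z=z'.
\end{equation}
Indeed, the first $D$ coordinates give $i\,\pi_i(x-x')=j\,\pi_j(x-x')$. For $s<b(j)$, this says that $j(x_s-x_s')$ equals $0$ or $i(x_s-x'_s)$, so $x_s=x_s'$. Thus $\pi_jx=\pi_jx'$, and so $z=z'$. In particular, the ends of an edge are $j$-linked for exactly one $j$, which we call the \textit{type} of the edge.

\textit{The rank.} Let $F_j$ be the $0$--$1$ matrix of the relation of being $j$-linked, and let $J$ be that of the relation $z=z'$. Two vertices with $z=z'$ are $j$-linked exactly when $j$ is the first position at which the strings $x$ and $x'$ differ. Hence
\[
J-\sum_{j=1}^mF_j=I-A(\Gamma).
\]
The matrix $J$ has rank $|Z|$. The row of $F_j$ at $p$ depends only on $\lambda_j(p)$ and $x_{b(j)}$, and $\lambda_j$ takes at most $2^{D+1}|Z|$ values. So over $\F_2$,
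\begin{equation}\label{RankPar}
\rank(A(\Gamma)+I)\leq|Z|\left(1+m2^{D+1}B\right)\leq 2^m(2m)^{D+2}DB^3 .
\end{equation}

\textit{Triangles.} Suppose that two edges of a triangle have the same type $j$. Then $\lambda_j$ is constant on the triangle, so by (\ref{TwoLabels}) the third edge also has type $j$. The $j$th bits of the three vertices would then be pairwise different, which is absurd.

So a triangle has three different types $i<j<l$. Name its vertices $p,p',p''$ so that $pp'$, $p'p''$ and $p''p$ have types $i$, $j$ and $l$, respectively. The components $z,z',z''$ cancel in the identity
\[
\bigl(\lambda_i(p')-\lambda_i(p)\bigr)+\bigl(\lambda_j(p'')-\lambda_j(p')\bigr)+\bigl(\lambda_l(p)-\lambda_l(p'')\bigr)=0.
\]
For $s\in[D]$, let $i_s=i$ if $s<b(i)$ and $i_s=0$ otherwise, and define $j_s,l_s$ in the same way. Then $i_s\leq j_s\leq l_s$, and the identity reads
\begin{align*}
(j_s-i_s)(x_s'-x_s)+(l_s-j_s)(x_s''-x_s)&=0\qquad(s\in[D]),\\
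\sum_{s=1}^D\Bigl((j_s-i_s)(x_s'^2-x_s^2)+(l_s-j_s)(x_s''^2-x_s^2)\Bigr)&=0.
\end{align*}
Subtracting $2x_s$ times the $s$th linear equation from the last equation, for every $s$, gives
\[
\sum_{s=1}^D\Bigl((j_s-i_s)(x_s'-x_s)^2+(l_s-j_s)(x_s''-x_s)^2\Bigr)=0.
\]
All terms are nonnegative, and $j_s-i_s=j-i>0$ when $s<b(i)$. Thus $\pi_ix=\pi_ix'$. Since $\lambda_i(p)=\lambda_i(p')$, we get $z=z'$, contradicting the adjacency of $p$ and $p'$.

\textit{The parameters.} Put $L=\log_2N$, $D=\lceil\sqrt{L/\log L}\,\rceil$ and $u=\lceil L/(2D)\rceil$, so that $L/2\leq m\leq L/2+D$. The graph has at least $B^{2D}\geq N$ vertices. The binary logarithm of the bound (\ref{RankPar}) is
\[
m+O(u+D\log m)=L/2+O\bigl(\sqrt{L\log L}\bigr).
\]
Property \ref{PConnect} completes the proof.
\end{proof}

\noindent\textbf{Remarks.}
An independent set indexes an identity submatrix of $A(\Gamma)+I$, so $\alpha(\Gamma)\leq\rank(A(\Gamma)+I)$; this is Haemers' bound \cite{Hae}. The graph just described therefore shows explicitly that $r(K_3,K_t)\geq t^{2-o(1)}$, where $r(\cdot,\cdot)$ is the Ramsey number. The best previous explicit bound was Alon's $\Omega(t^{3/2})$ \cite{Alon}; see \cite{IM} for a recent account.

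A single round of cancellation leaves pentagons. In Theorem \ref{Coset}, take $i<j$, $x\in C_i$, $y\in C_j$, a nonzero $v\in V_i$, and nonzero $v_1,v_2,v_3\in V_j$ with sum zero. Then $(x,v)$, $(x+y,v)$, $(y,v_1)$, $(y,v_2)$, $(y,v_3)$ lie in $S$ and sum to zero. In the next theorem we repeatedly cancel the newly added pieces in their turn, and Property \ref{PGram} takes over the role of convexity.

\begin{theorem}[The Gram family]\label{Main}
For every $k\geq1$ there is a constant $C_k$ with the following property. For all large $N$ there is a connected graph $\Gamma$ on $N$ vertices, with no odd cycle of length at most $2k+1$, such that over every field
\[
\rank(A(\Gamma)+I)\leq N^{\frac{k}{k+1}}\exp\left(C_k(\log N)^{2/3}(\log\log N)^{1/3}\right).
\]
In particular, its full-parity code has rate $1-N^{-1/(k+1)+o(1)}$.
\end{theorem}

\begin{proof}
Let $h$ be the even member of $\{k,k+1\}$. Let $r,D,u$ be positive integers, $B=2^u$ and $m=Du$. Fix subgroups
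\[
\Z^D=\Lambda_0\supset\Lambda_1\supset\cdots\supset\Lambda_m=B\Z^D,
\]
each of index two in the preceding one. We regard their elements as column vectors.

\textit{The vertices.} Consider the $D\times(k+1)$ matrices with entries in $\{0,\ldots,B-1\}$. The entries of their Gram matrices lie in $\{0,\ldots,DB^2-1\}$. Let $Y$ be a largest set of them with a common Gram matrix, and put $X=Y^r$. This is a subset of the group $G=(\Z^{D\times(k+1)})^r$, whose $r$ components we call \textit{blocks}. By the pigeonhole principle,
\begin{equation}\label{SizeX}
|X|\geq B^{(k+1)Dr}\,(DB^2)^{-(k+1)^2r}.
\end{equation}

\textit{The edges.} A \textit{mark} is a pair $(\beta,a)\in[r]\times[m]$, and it is said to lie in block $\beta$. A \textit{word} of length $j\geq0$ is a sequence of marks
\[
\sigma=\bigl((\beta_1,a_1),\ldots,(\beta_j,a_j)\bigr),\qquad \beta_1<\cdots<\beta_j.
\]
We write $|\sigma|=j$ and set $\beta_0=0$. For $\beta\in[r]$, let $\sigma[\beta]$ be the prefix of $\sigma$ formed by the marks in blocks before $\beta$. There are at most $M:=(rm+1)^h$ words of length at most $h$. Assign distinct integers $c_\sigma\in\{0,\ldots,M-1\}$ to them, and put $\gamma_\sigma=\gamma(c_\sigma)$.

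For a word $\sigma$ of length $j\leq h+1$, consider the following conditions on $g=(g_1,\ldots,g_r)\in G$:
\begin{enumerate}[label=(\alph*)]
\item for each $\beta\leq\beta_j$ we have $g_\beta=\delta_\beta\gamma_{\sigma[\beta]}$ with $\delta_\beta\in\Z^D$, and $\delta_{\beta_i}\in\Lambda_{a_i-1}\setminus\Lambda_{a_i}$ for each $i\in[j]$;
\item for each $\beta>\beta_j$ we have $g_\beta=0$;
\item for each $\beta>\beta_j$ we have $g_\beta\in\Z^D\gamma_\sigma$.
\end{enumerate}
Let $T_\sigma$ be the set defined by (a) and (b). When $j\leq h$, let $\widehat T_\sigma$ be the set defined by (a) and (c). For the empty word, $T_\emptyset=\{0\}$.

Suppose that $g\in T_\sigma$ and $j\geq1$. Then $\beta_j$ is the last nonzero block of $g$. The first column of that block is $\delta_{\beta_j}$, which determines $a_j$. The block also determines $\gamma_{\sigma[\beta_j]}$, and hence the other marks of $\sigma$. So the sets $T_\sigma$ are pairwise disjoint. Each is closed under negation, and we define
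\[
S=\bigcup_{|\sigma|=h+1}T_\sigma,\qquad \Gamma=\Gamma(X,S).
\]

\textit{The rank.} We claim that for every word $\sigma$ of length $j\leq h$,
\begin{equation}\label{Split}
[\widehat T_\sigma]=[T_\sigma]+\sum_{\mu}[T_{\sigma\mu}],
\end{equation}
where $\mu$ runs over the marks in blocks after $\beta_j$. The sets on the right are disjoint subsets of $\widehat T_\sigma$. Conversely, let $g\in\widehat T_\sigma\setminus T_\sigma$ be a difference of two elements of $X$. Its last nonzero block is some $\beta>\beta_j$, and $g_\beta=\delta\gamma_\sigma$ with $\delta\neq0$. As $\delta$ is the first column of $g_\beta$, its entries have absolute value less than $B$, so $\delta\notin\Lambda_m$. Hence $\delta\in\Lambda_{a-1}\setminus\Lambda_a$ for some $a\in[m]$, and $g\in T_{\sigma\mu}$ with $\mu=(\beta,a)$. This proves (\ref{Split}).

The alternating sum of the identities (\ref{Split}) telescopes. Since $h$ is even,
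\begin{equation}\label{Telescope}
\sum_{|\sigma|\leq h}(-1)^{|\sigma|}[\widehat T_\sigma]=[T_\emptyset]+(-1)^h[S]=I+A(\Gamma).
\end{equation}

Each $\Lambda_{a-1}\setminus\Lambda_a$ is a single coset of $\Lambda_a$. So $\widehat T_\sigma$ is a coset of the subgroup $K_\sigma$ whose component in block $\beta$ is $\Lambda_{a_i}\gamma_{\sigma[\beta]}$ if $\beta=\beta_i$ for some $i\in[j]$, and $\Z^D\gamma_{\sigma[\beta]}$ otherwise.

To count cosets, let $0\leq c<M$, and let $p\in Y$ have columns $p^{(0)},\ldots,p^{(k)}$. The class of $p$ modulo $\Z^D\gamma(c)$ is determined by the vectors $p^{(i)}-c^ip^{(0)}$, $i\in[k]$. Each of their $Dk$ entries takes at most $2M^kB$ values. Replacing $\Z^D$ by $\Lambda_a$ splits each class into at most $2^m$ classes, and this happens in at most $h$ blocks. Thus at most $2^{mh}(2M^kB)^{kDr}$ cosets of $K_\sigma$ meet $X$. By (\ref{Telescope}) and Property \ref{PCoset}, over every field
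\begin{equation}\label{RankMain}
\rank(A(\Gamma)+I)\leq M\,2^{mh}\,(2M^kB)^{kDr}.
\end{equation}

\textit{Odd cycles.} Suppose that $\Gamma$ has a closed walk of odd length $\ell\leq2k+1$. For $e\in[\ell]$, let $\sigma_e$ be the word of length $h+1$ such that the $e$th step lies in $T_{\sigma_e}$. For a word $\tau$, let $n(\tau)$ be the number of $e$ for which $\tau$ is a prefix of $\sigma_e$. Then $n(\emptyset)=\ell$, and $n(\tau)=\sum_\mu n(\tau\mu)$ whenever $|\tau|\leq h$.

We claim that if $|\tau|\leq h$ and $n(\tau)>0$, then $n(\tau\mu)$ is positive and even for some mark $\mu$. Among the marks $\mu=(\beta,a)$ with $n(\tau\mu)>0$, take $\beta$ as large as possible, and then $a$ as small as possible. Project the walk to block $\beta$. This gives a closed sequence in $Y$. Its $e$th step is zero if all marks of $\sigma_e$ lie before block $\beta$, and otherwise has the form $\delta_e\gamma_{\sigma_e[\beta]}$. Property \ref{PGram} yields
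\begin{equation}\label{Balanced}
\sum_{e:\ \sigma_e[\beta]=\tau}\delta_e=0.
\end{equation}
The condition $\sigma_e[\beta]=\tau$ means that $\sigma_e$ begins with $\tau$ and that its next mark lies in block $\beta$ or later. By the choice of $\mu$, this next mark is $(\beta,a')$ with $a'\geq a$, and so $\delta_e\in\Lambda_{a'-1}\setminus\Lambda_{a'}$. Hence every term of (\ref{Balanced}) lies in $\Lambda_{a-1}$, and exactly $n(\tau\mu)$ of them lie outside $\Lambda_a$. Since $\Lambda_{a-1}/\Lambda_a$ has order two, $n(\tau\mu)$ is even, as claimed.

It follows that if $|\tau|\leq h$ and $n(\tau)$ is odd, then there is another mark $\mu'$ for which $n(\tau\mu')$ is odd and at most $n(\tau)-2$. Applying this $h+1$ times, starting from the empty word, gives $1\leq\ell-2(h+1)$. Thus $\ell\geq2k+3$, a contradiction.

\textit{The parameters.} Implied constants now depend on $k$. Put
\[
L=\log_2N,\qquad w=L^{2/3}(\log L)^{1/3},\qquad r=D=\left\lceil(L/\log L)^{1/3}\right\rceil,
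\]
and take $N$ so large that $r\geq4(k+1)$ and $(k+1)r^2<L$. Let $u$ be the least positive integer with
\[
(k+1)r^2u-(k+1)^2r(2u+\log_2r)\geq L.
\]
Then $u\geq2$, and $|X|\geq N$ by (\ref{SizeX}). The inequality fails for $u-1$. Since $2(k+1)^2r\leq(k+1)r^2/2$, this gives $r^2u=O(L)$. Consequently $m=ru=O(w)$ and $\log M=O(\log L)$. Using the failure for $u-1$ once more, we get $(k+1)r^2u\leq L+O(w)$. The binary logarithm of the bound (\ref{RankMain}) is therefore
\[
kr^2u+O(m+r^2\log M)\leq\frac{k}{k+1}L+O(w).
\]
Property \ref{PConnect} gives the required graph, and Theorem \ref{Lower} shows that its rate is as stated.
\end{proof}

\begin{corollary}\label{Cor}
Fix $k\geq1$.
\begin{enumerate}[label=(\alph*)]
\item Among graphs on $N$ vertices with no odd cycle of length at most $2k+1$, the least redundancy of a storage code over any given alphabet is $N^{k/(k+1)+o(1)}$. So is the least rank of $A(\Gamma)+I$ over any given field.
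\item As $t\to\infty$, we have $r(C_{2k+1},K_t)=t^{1+1/k+o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds in (a) follow from Theorem \ref{Lower} and $\alpha(\Gamma)\leq\rank(A(\Gamma)+I)$. The upper bounds follow from Theorem \ref{Main}. For an alphabet of size $q$, take the product of the null spaces of $A(\Gamma)+I$ over the fields $\F_p$, where $p$ runs over the prime factors of $q$ with multiplicity.

The graphs of Theorem \ref{Main} contain no $C_{2k+1}$ and have independence number $N^{k/(k+1)+o(1)}$, which gives the lower bound in (b). The upper bound $r(C_{2k+1},K_t)=O(t^{1+1/k})$ is proved in \cite{EFRS}.
\end{proof}

\noindent\textbf{Remark.}
For $k=1$ and the real field, part (a) determines the exponent in the triangle-free Rank--Ramsey problem of Beniamini, Linial and Shraibman \cite{BLS}, which \cite{LWZ} left between $1/2$ and $3/4$. Part (b) is classical for $k=1$. For $k\geq2$, the best earlier lower bounds known to us have exponent $10/7$ for $C_5$ \cite{CMMV}, and exponent slightly above $1+1/(2k-1)$ for longer cycles \cite{CMMV,CJMPS}.

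\vspace{0.1in}
\noindent\textbf{The Density of the Constructed Graphs}
\vspace{0.1in}

In the graph $\Gamma(X,S)$ of Theorem \ref{Main}, a neighbor of a given vertex is determined by a word of length $h+1$ and the first columns of the neighbor's $r$ blocks. The maximum degree is thus at most $(rm)^{h+1}B^{Dr}=N^{1/(k+1)+o(1)}$. This exponent cannot be lowered: by Tur\'an's theorem, a graph with independence number $N^{k/(k+1)+o(1)}$ has average degree at least $N^{1/(k+1)-o(1)}$.

One can also measure the rate against the maximum degree $\Delta$. In Theorem \ref{Coset}, replace each $V_i$ by an $i$-dimensional $\F_2$-subspace of it. The graph remains triangle-free, and it is regular of degree $\Delta=(r-1)2^r+1$. Every coset in the rank computation now has $2^r$ elements, so
\[
R(\scrC)\geq1-\frac{r+1}{2^r}=1-O\left(\frac{(\log\Delta)^2}{\Delta}\right).
\]
All components are isomorphic, so each has this rate. Triangle-free graphs of maximum degree $\Delta$ have $\alpha(\Gamma)=\Omega(N\log\Delta/\Delta)$ \cite{AKS}. Hence this value of $1-R(\scrC)$ is optimal up to a factor $O(\log\Delta)$.

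\section{Ranks, Gram matrices and independent sets}\label{SecProofs}

We now supply the three properties used in Section \ref{SecConstruction}, and then the proof of Theorem \ref{Lower}.

\begin{lemma}\label{LemCoset}
Property \ref{PCoset} holds.
\end{lemma}

\begin{proof}
Whether $p-p'\in T$ depends on $p$ only through the coset $p+K$. So elements of $X$ in the same coset index equal rows of $[T]$.
\end{proof}

\begin{lemma}\label{LemConnect}
Property \ref{PConnect} holds.
\end{lemma}

\begin{proof}
Pass to an induced subgraph on $N$ vertices, and suppose that it has $c$ components. Its matrix $A+I$ is a principal submatrix of $A(\Gamma)+I$ with $c$ nonzero diagonal blocks. So over any field both $c$ and $\rank(A+I)$ are at most $d:=\rank(A(\Gamma)+I)$. Join the components by $c-1$ new edges to make the graph connected. These edges are bridges, so they lie on no cycle. Each raises the rank by at most two, and the final rank is at most $3d$.
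\end{proof}

The next lemma says that a rank-one step which preserves the Gram matrix is the reflection in the hyperplane orthogonal to $\delta$.

\begin{lemma}\label{LemReflect}
Let $p$ be a real $D\times(k+1)$ matrix, $\delta\in\R^D$ and $\gamma=\gamma(c)$. If $p$ and $p+\delta\gamma$ have the same Gram matrix, then $\delta\tp p=-\frac12|\delta|^2\gamma$.
\end{lemma}

\begin{proof}
Put $y=\delta\tp p+\frac12|\delta|^2\gamma$. Then
\[
0=(p+\delta\gamma)\tp(p+\delta\gamma)-p\tp p=\gamma\tp y+y\tp\gamma.
\]
The first entry of $\gamma$ is $1$, so the top left entry of this equation shows that the first entry of $y$ is $0$. The first row then reads $y=0$.
\end{proof}

\begin{proposition}\label{PropGram}
Property \ref{PGram} holds.
\end{proposition}

\begin{proof}
Steps with $\delta_e=0$ may be deleted, so assume that there are none. Write $\gamma_e=\gamma(c_e)$. Let $E\subseteq\R^D$ be the span of the $\delta_e$, and let $d$ be the dimension of the span of the $\gamma_e$.

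Since $p_{e-1}=p_0+\sum_{f<e}\delta_f\gamma_f$, Lemma \ref{LemReflect} gives
\[
-\tfrac12|\delta_e|^2\gamma_e=\delta_e\tp p_0+\sum_{f<e}(\delta_e\tp\delta_f)\gamma_f .
\]
By induction on $e$, every $\gamma_e$ lies in the subspace $\{\delta\tp p_0\mid\delta\in E\}$. Hence $d\leq\dim E$.

On the other hand, $\sum_e\delta_e\gamma_e=p_\ell-p_0=0$. So the $D\times\ell$ matrix with columns $\delta_e$, multiplied by the $\ell\times(k+1)$ matrix with rows $\gamma_e$, is zero. This forces $\dim E+d\leq\ell$. Together the two inequalities give $2d\leq\ell\leq2k+1$, so $d\leq k$.

By the Vandermonde determinant, any $k+1$ or fewer distinct vectors $\gamma(c)$ are linearly independent. Thus the $c_e$ take at most $k$ distinct values, and the corresponding vectors $\gamma(c)$ are linearly independent. The equation
\[
\sum_c\Bigl(\sum_{e:\,c_e=c}\delta_e\Bigr)\gamma(c)=0
\]
now shows that each inner sum vanishes.
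\end{proof}

\begin{proof}[Proof of Theorem \ref{Lower}]
In a storage code, the symbols on an independent set are determined by the symbols outside it. Hence $|\scrC|\leq q^{N-\alpha(\Gamma)}$.

Put $\rho=N^{1/(k+1)}$. In a nonempty induced subgraph of $\Gamma$, fix a vertex and let $U_i$ be the set of vertices at distance $i$ from it, with $U_{-1}=\emptyset$. The sets $U_0,\ldots,U_k$ are independent, since an edge inside $U_i$ gives an odd cycle of length at most $2i+1$. As $|U_{k+1}|\leq N$, there is a least $i\in\{0,\ldots,k\}$ with $|U_{i+1}|\leq\rho|U_i|$. By minimality, $U_i$ is nonempty and $|U_{i-1}|\leq|U_i|$.

Select the vertices of $U_i$ and delete $U_{i-1}\cup U_i\cup U_{i+1}$. This removes all their neighbors, and at most $3\rho|U_i|$ vertices in total. Starting from $\Gamma$ and repeating until nothing remains, we select an independent set of size at least $N/(3\rho)$.
\end{proof}

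\vspace{0.2in}
\noindent{\bf Acknowledgements.} The starting point of this work is the cancellation method of \cite{BZ,HX,BSY}. Obtaining a matrix of low rank with nonzero diagonal by cancelling cliques against bipartite graphs goes back to \cite{CPR}. The use of convexity to remove triangles is due to Behrend \cite{Beh} and to Ruzsa and Szemer\'edi \cite{RS}, and its version with many slopes to Erd\H{o}s, Frankl and R\"odl \cite{EFR}. Mubayi and Verstra\"ete \cite{MV} placed random triangle-free graphs inside the edges of the resulting hypergraphs. Gowers and Janzer \cite{GJ} gave a different extension of Behrend's idea that also prescribes inner products.

\begin{thebibliography}{99}
\small

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \textit{J. Combin. Theory Ser. A} 29 (1980), 354--360.

\bibitem{Alon} N. Alon, Explicit Ramsey graphs and orthonormal labelings, \textit{Electron. J. Combin.} 1 (1994), R12.

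\bibitem{BSY} A. Barg, M. Schwartz and L. Yohananov, Storage codes on coset graphs with asymptotically unit rate, arXiv:2212.12117.

\bibitem{BZ} A. Barg and G. Z\'emor, High-rate storage codes on triangle-free graphs, arXiv:2110.02378.

\bibitem{Beh} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \textit{Proc. Natl. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{BLS} G. Beniamini, N. Linial and A. Shraibman, The Rank-Ramsey problem and the log-rank conjecture, preprint, 2024.

\bibitem{CJMPS} M. Campos, M. Jenssen, M. Michelen, F. Pfender and J. Sahasrabudhe, A polynomial improvement for the odd cycle-complete Ramsey numbers, arXiv:2511.10641.

\bibitem{CPR} B. Codenotti, P. Pudl\'ak and G. Resta, Some structural properties of low-rank matrices related to computational complexity, \textit{Theoret. Comput. Sci.} 235 (2000), 89--107.

\bibitem{CMMV} D. Conlon, S. Mattheus, D. Mubayi and J. Verstra\"ete, Ramsey numbers and the Zarankiewicz problem, arXiv:2307.08694.

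\bibitem{DHWX} H. Deng, H. Huang, G. Weng and Q. Xiang, The BCH family of storage codes on triangle-free graphs is of unit rate, arXiv:2310.04820.

\bibitem{EFRS} P. Erd\H{o}s, R. J. Faudree, C. C. Rousseau and R. H. Schelp, On cycle-complete graph Ramsey numbers, \textit{J. Graph Theory} 2 (1978), 53--64.

\bibitem{EFR} P. Erd\H{o}s, P. Frankl and V. R\"odl, The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent, \textit{Graphs Combin.} 2 (1986), 113--121.

\bibitem{GH} A. Golovnev and I. Haviv, The (generalized) orthogonality dimension of (generalized) Kneser graphs: bounds and applications, arXiv:2002.08580.

\bibitem{GJ} W. T. Gowers and B. Janzer, Generalizations of the Ruzsa--Szemer\'edi and rainbow Tur\'an problems for cliques, arXiv:2003.02754.

\bibitem{Hae} W. Haemers, An upper bound for the Shannon capacity of a graph, in \textit{Algebraic Methods in Graph Theory}, Colloq. Math. Soc. J\'anos Bolyai 25 (1981), 267--272.

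\bibitem{HX} H. Huang and Q. Xiang, Construction of storage codes of rates approaching one on triangle-free graphs, arXiv:2301.01668.

\bibitem{IM} F. Ihringer and S. Mattheus, An improved algebraic construction for Ramsey numbers, arXiv:2608.21769.

\bibitem{LWZ} Y. Lu, Q. Wu and Q. Zhou, Triangle-free Rank--Ramsey graphs from ordered incidence lifts, arXiv:2610.22902.

\bibitem{Maz} A. Mazumdar, Storage capacity of repairable networks, \textit{IEEE Trans. Inform. Theory} 61 (2015), 5810--5821.

\bibitem{MV} D. Mubayi and J. Verstra\"ete, Erd\H{o}s--Rogers functions for arbitrary pairs of graphs, preprint, 2024.

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, in \textit{Combinatorics}, Colloq. Math. Soc. J\'anos Bolyai 18 (1978), 939--945.

\bibitem{SD} K. Shanmugam and A. G. Dimakis, Bounding multiple unicasts through index coding and locally repairable codes, in \textit{Proc. IEEE Int. Symp. Inform. Theory} (2014), 296--300.

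\bibitem{Zab} A. L. Zabokritskiy (Yohananov), Asymptotically unit-rate storage codes from binary BCH codes, arXiv:2610.01733.

\end{thebibliography}

\end{document}
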